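# Thurston stability and invariant random orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use random sampling to construct a conjugation-invariant probability measure on the left orders of the group of $C^1$ diffeomorphisms of an interval, and of the group of $C^1$ germs. It follows that every countable subgroup has a recurrent order, which strengthens Thurston's stability theorem in dimension one. As a further consequence we obtain a relative stability theorem, and new locally indicable groups with no faithful $C^1$ action on the closed interval.

## 1. Introduction

We first recall how the orderability properties of a group are read off from a single dynamical system.

A *left order* on a group $G$ is determined by its sign function $s:G\to\{-1,0,1\}$, with $g<h$ if and only if $s(g^{-1}h)=1$. The sign functions are characterized by the conditions

- (O1) $s(g)=0$ if and only if $g=1$,
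- (O2) $s(g^{-1})=-s(g)$,
- (O3) if $s(g)=s(h)=1$ then $s(gh)=1$.

They form a compact space $LO(G)\subseteq\{-1,0,1\}^G$, on which $G$ acts by
$$(h\cdot s)(g)=s(h^{-1}gh).$$
The fixed points are the bi-invariant orders. By an *invariant random order* on $G$ we mean a $G$-invariant Radon probability measure on $LO(G)$. Such a measure restricts to an invariant random order on every subgroup.

An order $s$ is *recurrent* if, for every $h\in G$ and every finite $F\subseteq G$, there are infinitely many $n>0$ with $h^n\cdot s=s$ on $F$. A group is *locally indicable* if each nontrivial finitely generated subgroup maps onto $\mathbb Z$. Witte Morris [M] introduced recurrent orders. His argument shows that, for a countable group,
$$\text{invariant random order}\ \Longrightarrow\ \text{recurrent order}\ \Longrightarrow\ \text{locally indicable}.$$
He also showed that the last implication is strict: for a free subgroup $F_2$ of finite index in $SL_2(\mathbb Z)$, the group $F_2\ltimes\mathbb Z^2$ is locally indicable and has no recurrent order.

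We turn to diffeomorphisms. Let $\mathcal D=\mathrm{Diff}^1_+([0,1))$, which contains $\mathrm{Diff}^1_+([0,1])$. Let $\mathcal G$ be the group of germs at $0$ of elements of $\mathcal D$. *Thurston's stability theorem* [T] says, in dimension one, that $\mathcal G$ and $\mathcal D$ are locally indicable. These groups are not bi-orderable.

Calegari [Ca] found topological actions of locally indicable groups on the interval that are not conjugate to $C^1$ actions. Navas [N] then found a finitely generated locally indicable group with no faithful $C^1$ action on the interval at all. His example is $F_2\ltimes\mathbb Z^2$, the group of Witte Morris. This raises the question whether the absence of a recurrent order is itself an obstruction: *does every countable group of $C^1$ diffeomorphisms of $[0,1]$ have a recurrent order?* We know of no earlier answer, even for finitely generated groups.

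We answer the question affirmatively, by proving the strongest of the three properties above.

**Main Theorem.** *Each of the groups $\mathcal G$ and $\mathcal D$ has an invariant random order. Hence so does every subgroup of $\mathcal G$, of $\mathcal D$, or of $\mathrm{Diff}^1_+([0,1])$.*

The germs are treated in section 2, and the interval in section 3. We order germs by their displacement at a sequence of independent random points near $0$. The law of the whole sequence is far from invariant under conjugation. However, the signs of finitely many germs depend only on a bounded number of conditional probabilities, and these are almost invariant, however small the supports of the germs may be.

Two of the ingredients are classical: ordering homeomorphisms by a sequence of points (see [DNR]), and ordering them at the first point of their support, as Chehata [Ch] did for piecewise linear maps. The almost invariance of Lebesgue measure near a fixed point was used by Witte and Zimmer [WZ] in connection with property (T).

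**Corollary 1 (Recurrence).** *Every countable subgroup of $\mathcal G$ or $\mathcal D$ has a recurrent order.*

For a finitely generated group $N$ let
$$S(N)=\big(\mathrm{Hom}(N,\mathbb R)\setminus\{0\}\big)/\mathbb R_{>0}$$
be its character sphere.

**Corollary 2 (Relative stability).** *Let $N$ be a finitely generated normal subgroup of a group $\Gamma$. Suppose that the conjugation action of $\Gamma$ on $S(N)$ preserves no probability measure. Then every homomorphism from $\Gamma$ to $\mathcal G$ or to $\mathcal D$ is trivial on $N$.*

Thurston's theorem is the case in which $S(N)$ is empty. The nearest earlier relative statement known to us is that of Bonatti, Kim, Koberda and Triestino [BKKT]. It concerns a group $N\rtimes\mathbb Z$ acting hyperbolically on $\mathrm{Hom}(N,\mathbb R)$, and actions on compact manifolds that are $C^1$-close to the trivial one. Corollary 2 has no smallness hypothesis.

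Here are three examples, which are verified in section 3.

(a) The braid group $B_4$ is locally indicable, but every homomorphism from $B_4$ to $\mathcal G$ or $\mathcal D$ factors through $B_3$. In contrast, the pure braid subgroup of $B_4$ is residually torsion-free nilpotent, and so embeds in $\mathrm{Diff}^1_+([0,1])$ by Farb and Franks [FF].

(b) There is a locally indicable hyperbolic group which embeds in neither $\mathcal G$ nor $\mathcal D$.

(c) Let $L$ be a leaf of a transversely oriented $C^1$ foliation of codimension one. Suppose that $L$ is a bundle whose fibre is a closed oriented surface of genus $g\ge1$, and that the monodromy has finite index in $Sp_{2g}(\mathbb Z)$. Then the holonomy of $L$ is trivial along the fibres.

The Main Theorem is not a characterization of the subgroups of $\mathrm{Diff}^1_+([0,1])$, since some bi-orderable groups do not embed in it [BLT]. It also does not cover the open interval, which Navas's theorem does for his particular group. Finally, Thurston's theorem applies to germs tangent to the identity in every dimension. Our proof is one-dimensional, and we do not know whether those groups have invariant random orders.

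## 2. Orders obtained by sampling

This section constructs the invariant random order on $\mathcal G$. It will be the building block for $\mathcal D$ in section 3.

For each $g\in\mathcal G$ choose an increasing $C^1$ diffeomorphism $\tilde g$ of $[0,\infty)$ with germ $g$, taking $\tilde 1=\mathrm{id}$. Any finite set of relations in $\mathcal G$ is satisfied by these representatives on some interval $[0,r)$.

Let $\Omega=\{-1,0,1\}^{\mathcal G}$, with $\mathcal G$ acting by the same formula as on $LO(\mathcal G)$. A *cylinder function* on $\Omega$ is a real function of finitely many coordinates. These functions are dense in $C(\Omega)$. Thus a Radon probability measure on $\Omega$ is the same thing as a positive linear functional on the cylinder functions taking the value $1$ at $1$.

**Definition 2.1.** For a sequence $x=(x_1,x_2,\dots)$ in $(0,\infty)$ define $s_x\in\Omega$ by
$$s_x(g)=\operatorname{sign}\big(\tilde g(x_i)-x_i\big),$$
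where $i$ is the least index with $\tilde g(x_i)\ne x_i$. If there is no such index, put $s_x(g)=0$.

For a probability measure $\nu$ on $(0,\infty)$ and a cylinder function $f$, let $E_\nu(f)$ be the expectation of $f(s_x)$ when the $x_i$ are independent with law $\nu$. Let $\lambda_r$ be the uniform measure on $(0,r)$, and write $E_r=E_{\lambda_r}$. ∎

The function $r\mapsto E_r(f)$ is measurable, by Fubini's theorem, since we can take $x_i=r\xi_i$ with $\xi_i$ uniform on $(0,1)$.

**Proposition 2.2.**

(i) *Let $C\subseteq\Omega$ be the set where one given instance of (O1), (O2) or (O3) fails. Then $E_r(1_C)=0$ for all sufficiently small $r$.*

(ii) *Let $h\in\mathcal G$ and let $f$ be a cylinder function. Write $(f\circ h)(s)=f(h\cdot s)$. Then, for all sufficiently small $r$,*
$$E_r(f\circ h)=E_{\tilde h_*\lambda_r}(f).$$

*Proof.* (i) We have $s_x(1)=0$. If $g\neq1$, the points of $(0,r)$ moved by $\tilde g$ form a nonempty open set. Almost surely some $x_i$ lies in it, which gives (O1).

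For small $r$, the representative of $g^{-1}$ agrees with $\tilde g^{-1}$ on $(0,r)$. This map moves the same points as $\tilde g$, in the opposite direction. This gives (O2).

For (O3) take $r$ so small that $\widetilde{gh}=\tilde g\tilde h$ on $(0,r)$, and suppose $s_x(g)=s_x(h)=1$. Let $i$ be the least index such that $x_i$ is moved by at least one of $\tilde g,\tilde h$. The earlier points are fixed by $\tilde g\tilde h$. Neither map moves $x_i$ to the left, so
$$\tilde g\tilde h(x_i)\ge\tilde g(x_i)\ge x_i,$$
and at least one inequality is strict. Hence $s_x(gh)=1$.

(ii) Let $F$ be a finite set of coordinates on which $f$ depends. Take $r$ so small that the representative of $h^{-1}gh$ is $\tilde h^{-1}\tilde g\tilde h$ on $(0,r)$ for all $g\in F$. Since $\tilde h$ is increasing,
$$\operatorname{sign}\big(\tilde h^{-1}\tilde g\tilde h(y)-y\big)=\operatorname{sign}\big(\tilde g(\tilde h y)-\tilde h y\big).$$
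Thus $h\cdot s_x$ agrees on $F$ with the sign function of the sequence $(\tilde h x_1,\tilde h x_2,\dots)$. The terms of this sequence are independent with law $\tilde h_*\lambda_r$. ∎

The number of points that must be sampled to determine $s_x(g)$ may be arbitrarily large. The next estimate does not depend on it.

**2.3. Sampling Lemma.** *Let $\nu,\nu'$ be probability measures on $(0,\infty)$ with*
$$K^{-1}\nu\le\nu'\le K\nu .$$
*If $f$ is a cylinder function of $m$ coordinates and $|f|\le1$, then*
$$|E_{\nu'}(f)-E_\nu(f)|\le 2\,(K^{2m}-1).$$

*Proof.* For a finite set $F\subseteq\mathcal G$ and $\sigma\in\{-1,0,1\}^F$, let $P_\nu(F,\sigma)$ be the probability that $s_x|_F=\sigma$. We claim that
$$P_{\nu'}(F,\sigma)\le K^{2|F|}\,P_\nu(F,\sigma).\tag{1}$$
We argue by induction on $|F|$, the empty case being trivial.

Let $U$ be the set of points moved by some $\tilde g$ with $g\in F$. If $\nu(U)=0$ then $\nu'(U)=0$. In that case $s_x|_F=0$ almost surely for both measures, and (1) holds.

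Suppose $\nu(U)>0$. For each nonzero $\tau\in\{-1,0,1\}^F$ put
$$U_\tau=\{y:\operatorname{sign}(\tilde g(y)-y)=\tau(g)\text{ for all }g\in F\},\qquad F_\tau=\{g\in F:\tau(g)=0\}.$$
The sets $U_\tau$ partition $U$, and each $F_\tau$ is a proper subset of $F$.

Almost surely there is a first index $i$ with $x_i\in U$. The point $x_i$ lies in $U_\tau$ with probability $\nu(U_\tau)/\nu(U)$. The later points are independent of it, and are again independent with law $\nu$. If $x_i\in U_\tau$, then $s_x=\tau$ on $F\setminus F_\tau$, and the signs on $F_\tau$ are decided by the later points. Therefore
$$P_\nu(F,\sigma)=\sum_\tau\frac{\nu(U_\tau)}{\nu(U)}\;P_\nu\big(F_\tau,\sigma|_{F_\tau}\big),$$
where the sum is over the nonzero $\tau$ that agree with $\sigma$ on $F\setminus F_\tau$.

The same formula holds for $\nu'$, and
$$\frac{\nu'(U_\tau)}{\nu'(U)}\le K^2\,\frac{\nu(U_\tau)}{\nu(U)}.$$
The inductive hypothesis now gives (1).

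Take for $F$ the $m$ coordinates of $f$. By (1), the positive parts of the differences $P_{\nu'}(F,\sigma)-P_\nu(F,\sigma)$ sum to at most $K^{2m}-1$. The differences themselves sum to $0$. Hence their absolute values sum to at most $2(K^{2m}-1)$. ∎

**Theorem 2.4.** *The group $\mathcal G$ has an invariant random order $\mu$.*

*Proof.* For $T>0$ and a cylinder function $f$ set
$$M_T(f)=\frac1T\int_{e^{-2T}}^{e^{-T}}E_r(f)\,\frac{dr}{r}.$$
Fix a nonprincipal ultrafilter on the positive integers, and let $\mu(f)$ be the limit of $M_T(f)$ along it. This defines a Radon probability measure $\mu$ on $\Omega$.

The complement of $LO(\mathcal G)$ is the union of the open and closed sets $C$ of Proposition 2.2(i). Each of them has measure zero. Any compact subset of the complement is covered by finitely many of them, so $\mu$ is carried by $LO(\mathcal G)$.

It remains to prove invariance. Fix $h\in\mathcal G$ and a cylinder function $f$ of $m$ coordinates with $|f|\le1$. Put
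$$K_r=\frac{\max_{[0,r]}\tilde h'}{\min_{[0,r]}\tilde h'}.$$
Since $\tilde h'$ is continuous and positive, $K_r\to1$ as $r\to0$.

The measures $\tilde h_*\lambda_r$ and $\lambda_{\tilde h(r)}$ live on the same interval $(0,\tilde h(r))$. At the point $\tilde h(y)$, the density of the first with respect to the second is
$$\frac{\tilde h(r)}{r\,\tilde h'(y)}.$$
By the mean value theorem this lies in $[K_r^{-1},K_r]$. Proposition 2.2(ii) and Lemma 2.3 give, for small $r$,
$$\big|E_r(f\circ h)-E_{\tilde h(r)}(f)\big|\le2\,(K_r^{2m}-1).$$
Consequently, as $T\to\infty$,
$$M_T(f\circ h)=\frac1T\int_{e^{-2T}}^{e^{-T}}E_{\tilde h(r)}(f)\,\frac{dr}r+o(1).\tag{2}$$

Substitute $\rho=\tilde h(r)$ in (2). We have
$$\frac{d\rho}{\rho}=\frac{r\,\tilde h'(r)}{\tilde h(r)}\,\frac{dr}{r},$$
and the factor $r\tilde h'(r)/\tilde h(r)$ lies in $[K_r^{-1},K_r]$. It therefore tends to $1$ uniformly on the range of integration.

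Also $\log\tilde h(r)-\log r$ is bounded near $0$. So the new range of integration differs from $[e^{-2T},e^{-T}]$ by a set whose measure for $d\rho/\rho$ is bounded independently of $T$.

Thus the right side of (2) is $M_T(f)+o(1)$, and $\mu(f\circ h)=\mu(f)$. ∎

## 3. The invariant random order on the interval

We now place an independent copy of $\mu$ at each point of $[0,1)$ and complete the proof of the Main Theorem.

For $h\in\mathcal D$ and $p\in[0,1)$ let $h_p\in\mathcal G$ be the germ of
$$y\mapsto h(p+y)-h(p)\qquad(y\ge0).$$
Then $(gh)_p=g_{h(p)}h_p$. For $g\ne1$ put
$$p(g)=\inf\{y:g(y)\ne y\}.$$
The map $g$ fixes $[0,p(g)]$ pointwise, and $g_{p(g)}\ne1$.

Let $X=\prod_{p\in[0,1)}LO(\mathcal G)$. Give $X$ the product of the measures $\mu$ of Theorem 2.4, regarded as a Radon measure through its values on cylinder functions. For $\mathbf s=(s_p)\in X$ define
$$\Phi(\mathbf s)(1)=0,\qquad \Phi(\mathbf s)(g)=s_{p(g)}\big(g_{p(g)}\big)\quad(g\ne1).$$

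Conditions (O1) and (O2) hold for $\Phi(\mathbf s)$, since $p(g^{-1})=p(g)$ and $(g^{-1})_{p(g)}=(g_{p(g)})^{-1}$. For (O3), let $g,h$ be positive and put $p=\min(p(g),p(h))$. Each of $g_p,h_p$ is either trivial or positive for $s_p$, and they are not both trivial. So $(gh)_p=g_ph_p$ is positive for $s_p$. It follows that $p(gh)=p$ and that $gh$ is positive.

We thus have a map $\Phi:X\to LO(\mathcal D)$. It is continuous, since each coordinate of $\Phi(\mathbf s)$ depends on at most one coordinate of one $s_p$.

Given $h\in\mathcal D$, define $\mathbf s'\in X$ by
$$s'_{h(q)}=h_q\cdot s_q\qquad(q\in[0,1)).$$
The map $\mathbf s\mapsto\mathbf s'$ permutes the factors of $X$ and acts on each by an element of $\mathcal G$. By Theorem 2.4 it preserves the product measure.

For $g\neq 1$ put $p=p(g)$ and $q=h^{-1}(p)$. Then
$$p(h^{-1}gh)=q,\qquad (h^{-1}gh)_q=h_q^{-1}g_p\,h_q,$$
and so
$$\big(h\cdot\Phi(\mathbf s)\big)(g)=s_q\big(h_q^{-1}g_ph_q\big)=s'_p(g_p)=\Phi(\mathbf s')(g).$$
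The image of the product measure under $\Phi$ is therefore an invariant random order on $\mathcal D$. This proves the Main Theorem. ∎

Only the right-hand germs of the maps were used. The same proof therefore applies to increasing homeomorphisms of $[0,1)$ that are piecewise $C^1$ diffeomorphisms.

*Proof of Corollary 1.* This step is due to Witte Morris [M]. Let $G$ be countable, with an invariant random order. Fix $h\in G$, a finite set $F$, and a pattern of signs on $F$. By the Poincaré recurrence theorem, almost every order with this pattern returns to it under infinitely many positive powers of $h$. There are only countably many such data, so almost every order is recurrent. ∎

*Proof of Corollary 2.* Let $\rho$ be a homomorphism from $\Gamma$ to $\mathcal G$ or $\mathcal D$, and suppose that $H=\rho(N)$ is nontrivial. Restricting orders to $H$, the Main Theorem gives a probability measure on $LO(H)$ that is invariant under $\rho(\Gamma)$, and in particular under $H$. As above, almost every order on $H$ is recurrent.

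A recurrent order is *Conradian*: for $g,h>1$ there is $n\ge1$ with $gh^n>h$. Indeed, recurrence gives $n\geq1$ with $h^{-n}gh^n>1$, whence $gh^n>h^n\ge h$.

We use Conrad's theorem [Co] (see also [DNR]): *a nontrivial finitely generated group with a Conradian order has a nonzero homomorphism to $\mathbb R$ that is nonnegative on all positive elements.*

Consider the closed set
$$Z=\{(s,[\phi])\in LO(H)\times S(H):\ \phi(g)\ge0\text{ whenever }s(g)=1\}.$$
Its projection to $LO(H)$ is injective. For if $[\phi]\ne[\psi]$, there is $g\in H$ with $\phi(g)>0>\psi(g)$, and then neither $g$ nor $g^{-1}$ can be positive for an order paired with both.

Hence $Z$ is the graph of a continuous equivariant map from a closed invariant subset of $LO(H)$ to $S(H)$. By Conrad's theorem this subset has full measure. We obtain a $\Gamma$-invariant probability measure on $S(H)$. Composition with $\rho$ embeds $S(H)$ equivariantly in $S(N)$, and this contradicts the hypothesis. ∎

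*Verification of the examples.* Let $A$ be a unipotent automorphism of a finite-dimensional real vector space, and let $v\neq0$. The directions of $A^nv$ converge to that of the last nonzero vector $(A-1)^kv$, which is fixed by $A$. By Poincaré recurrence, an $A$-invariant probability measure on the sphere of directions is carried by the fixed vectors of $A$.

So the hypothesis of Corollary 2 holds whenever *finitely many elements of $\Gamma$ act unipotently on $\mathrm{Hom}(N,\mathbb R)$ with no common nonzero fixed vector.*

(a) Let $N$ be the kernel of the map $B_4\to B_3$ that identifies the generators $\sigma_1$ and $\sigma_3$. It is classical that $N$ is free of rank two, and that $B_4$ acts on its abelianization through all of $SL_2(\mathbb Z)$; see [GL]. The two elementary matrices satisfy the criterion. Also $B_4$ is locally indicable, being an extension of $B_3\cong F_2\rtimes\mathbb Z$ by a free group.

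(b) Let $A\in SL_3(\mathbb Z)$ be the unipotent Jordan block, and let $B$ be its transpose. Clay and Pettet [CP] proved that every matrix in $GL_3(\mathbb Z)$ is induced by an atoroidal fully irreducible automorphism of $F_3$. Choose such automorphisms $\alpha,\beta$ for $A,B$. They have no common nontrivial power in $\mathrm{Out}(F_3)$, since $A$ and $B$ have none.

By Bestvina, Feighn and Handel [BFH], for large $m$ the classes of $\alpha^m,\beta^m$ then generate a free group, and the corresponding extension $\Gamma=F_3\rtimes F_2$ is hyperbolic. It is locally indicable, being free-by-free. The actions of $A^m$ and $B^m$ on $\mathrm{Hom}(F_3,\mathbb R)$ are unipotent, and their fixed spaces are different lines. Corollary 2 applies with $N=F_3$.

(c) Let $\Gamma=\pi_1(L)$, and let $N$ be the image of the fundamental group of the fibre $\Sigma$. Then $\mathrm{Hom}(N,\mathbb R)$ is an invariant subspace of $H^1(\Sigma;\mathbb R)$. The monodromy group contains a nonzero power of the transvection along each vector of a symplectic basis. These powers are unipotent and have no common nonzero fixed vector. The holonomy on either side of $L$ is a homomorphism $\Gamma\to\mathcal G$, and by Corollary 2 it is trivial on $N$. ∎
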